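\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{remark}{Remark}[section]
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\allowdisplaybreaks
\def\R{\mathbb{R}}
\def\A{\mathbb{A}}
\def\B{\mathbb{B}}
\def\SS{\mathbb{S}}
\def\H{\mathcal{H}}
\def\E{\mathcal{E}}
\def\dd{\mathfrak{d}}
\def\kk{\mathbf{k}}
\def\eps{\varepsilon}
\def\ov{\overline}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{Global weak solutions for the compressible Navier--Stokes and $Q$-tensor system with flow alignment and low adiabatic exponents}
\author{Claude}
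\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the Beris--Edwards system for a compressible nematic liquid crystal with pressure $\rho^\gamma$ in a bounded three-dimensional domain. Global weak solutions with large finite energy data are constructed for every value of the flow alignment parameter $\xi$ when $\gamma\ge4/3$, and for all $\gamma>9/8$ in the corotational case $\xi=0$. The viscosity may be anisotropic, with no restriction on the size of the anisotropy. Earlier results for this system required $\xi=0$, isotropic viscosity and $\gamma>3/2$. The main step is a substitute for the effective viscous flux identity. It shows that the oscillations of the pressure have finite variance and are nonnegatively correlated with those of $\dv u$.
\end{abstract}

\section{Introduction}

Let $U\subset\R^3$ be a smooth bounded domain. A compressible nematic liquid crystal in $U$ is described by a density $\rho\ge0$, a velocity $u$, and an order parameter $Q$ with values in the space $S_0$ of symmetric traceless $3\times3$ matrices. We consider the system
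\begin{align}
\rho_t+\nabla\cdot(\rho u)&=0,\label{mass}\\
(\rho u)_t+\nabla\cdot(\rho u\otimes u)+\nabla P&=\nabla\cdot(\A\nabla u+\sigma)-\nabla\cdot\big(L\nabla Q\odot\nabla Q-\mathcal F(Q)I_3\big),\label{mom}\\
Q_t+u\cdot\nabla Q-\SS(Q)\nabla u&=\Gamma\H,\label{Qeq}
\end{align}
where $P=\rho^\gamma$, with the initial and boundary conditions
\begin{equation}\label{IBC}
(\rho,\rho u,Q)|_{t=0}=(\rho_0,q_0,Q_0),\qquad u|_{\partial U}=0,\quad Q|_{\partial U}=Q_0|_{\partial U}.
\end{equation}
The data are assumed to satisfy
\begin{equation}\label{data}
\begin{gathered}
0\le\rho_0\in L^\gamma(U),\qquad q_0=0\ \text{ on }\{\rho_0=0\},\qquad |q_0|^2/\rho_0\in L^1(U),\\
Q_0\in H^1(U;S_0),\qquad Q_0|_{\partial U}\in H^{3/2}(\partial U).
\end{gathered}
\end{equation}
The last condition is necessary if $Q(t)$ is to lie in $H^2(U)$. We write $(\nabla u)_{ij}=\partial_ju_i$ and $(\nabla Q\odot\nabla Q)_{ij}=\partial_iQ:\partial_jQ$. The free energy density and the molecular field are
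\begin{align*}
\mathcal F(Q)&=\frac L2|\nabla Q|^2+\frac a2\tr(Q^2)-\frac b3\tr(Q^3)+\frac c4\tr^2(Q^2),\\
\H&=L\Delta Q-aQ+b\Big[Q^2-\frac{I_3}{3}\tr(Q^2)\Big]-cQ\tr(Q^2),
\end{align*}
with $L,\Gamma,c>0$ and $a,b\in\R$. The viscosity $\A$ is a constant symmetric linear map on $3\times3$ matrices such that
\begin{equation}\label{visc}
\A G:G\ge\nu|G|^2\quad\text{for all }G,\qquad\nu>0.
\end{equation}
The isotropic (Lam\'e) case is $\A G=\nu G+(\nu+\lambda)(\tr G)I_3$ with $2\nu+3\lambda\ge0$. Finally, put $M=Q+I_3/3$. For a matrix $G$ with symmetric part $A$ and skew part $\Omega$,
\begin{align}
\SS(Q)G&=\Omega Q-Q\Omega+\xi\big(AM+MA-2(M:A)M\big),\label{defS}\\
\sigma&=Q\H-\H Q-\xi\big(\H M+M\H-2(Q:\H)M\big).\label{defsigma}
\end{align}
The parameter $\xi\in\R$ measures the tendency of the molecules to align with the flow. When $\dv u=0$, \eqref{defS} is the usual Beris--Edwards expression \cite{BE,PZ11}. Writing $M:A$ in place of $Q:A$ keeps $\SS(Q)\nabla u$ traceless when $\dv u\ne0$.

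For incompressible flows, global weak solutions were obtained by Paicu--Zarnescu \cite{PZ11,PZ12} and, in bounded domains with arbitrary $\xi$, by Abels--Dolzmann--Liu \cite{ADL}. The compressible system was treated by Wang--Xu--Yu \cite{WXY}, who proved global existence for $\xi=0$, isotropic viscosity and $\gamma>3/2$, and left the case $\xi\ne0$ open. (We normalize the skew stress as in their energy law, $Q\H-\H Q=L(Q\Delta Q-\Delta Q\,Q)$.) Chen--Majumdar--Wang--Zhang \cite{CMWZ} extended this result to active liquid crystals. Bhandari--Majumdar--Ne\v{c}asov\'a \cite{BMN} allow $\gamma>1$, but their solutions satisfy the momentum equation only up to a Reynolds defect measure. Both papers take the alignment parameter to be zero.

When $Q$ is absent, \eqref{mass}--\eqref{mom} are the compressible Navier--Stokes equations. For isotropic viscosity, weak solutions were constructed by Lions \cite{L98} for $\gamma\ge9/5$ and by Feireisl--Novotn\'y--Petzeltov\'a \cite{FNP} for $\gamma>3/2$. This threshold was lowered very recently. Hong--Peng--Zhu \cite{HPZ} reached $\gamma>4/3$ on the torus, and remark that their proof extends to bounded domains. Liu--Zhang \cite{LZ} reached $\gamma>9/8$ in the whole space. For anisotropic viscosity the effective viscous flux identity, on which all these works rely, is no longer available. Bresch--Jabin \cite{BJ} treated small anisotropy with larger $\gamma$. Bresch--Burtea removed the smallness for the quasi-stationary Stokes system \cite{BB1} and treated the stationary Navier--Stokes system \cite{BB2}. To our knowledge, the evolution problem with large data and arbitrary anisotropy has remained open.

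In this paper we solve \eqref{mass}--\eqref{IBC} for every viscosity \eqref{visc}, provided that
\begin{equation}\label{range}
\xi\in\R\ \text{ and }\ \gamma\ge\frac43,\qquad\text{or}\qquad\xi=0\ \text{ and }\ \gamma>\frac98 .
\end{equation}
The proof in \cite{WXY} uses the fact that $\sigma$ is skew when $\xi=0$, so that it drops out of the effective viscous flux. For $\xi\ne0$ it does not. We show that, as far as density oscillations are concerned, equation \eqref{Qeq} forces $\Gamma\H=-\SS(Q)\nabla u$. The fluid therefore behaves as if it had the viscosity
\begin{equation}\label{defB}
\B(Q)=\A+\Gamma^{-1}\SS(Q)^*\SS(Q),
\end{equation}
which is anisotropic, variable and unbounded. The oscillation of $\dv u$ is then that of $P$ multiplied by a positive Fourier symbol. This gives a sign to its correlation with $P$, but not with other increasing functions of $\rho$. Bresch--Burtea \cite{BB1,BB2} found that such a sign yields compactness if one takes the power $1/\gamma$ of a pressure defect. Their argument needs $P\in L^2$, which is not known here. Our main observation is that the \emph{oscillations} of $P$ nevertheless have finite variance, and that this suffices.

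To go below $\gamma=3/2$ we bound $\rho u$ locally in $L^2_tH^{-\alpha}_x$ for some $\alpha<1$. This criterion and the exponent $9/8$ are due to Liu--Zhang \cite{LZ}. So is the plan of combining a determinant estimate, in the spirit of Serre \cite{Se}, with control from the momentum equation of the set where the momentum is large. We give a self-contained local version of their estimate which allows for the elastic stress. Test fields built from optimal transport maps are also used in \cite{Se,HPZ}.

The paper is organized as follows. Section 2 contains preliminaries and the main result, Theorem \ref{main}. In Section 3 we solve a system with artificial viscosity and artificial damping by the Faedo--Galerkin method, and in Section 4 we remove the artificial viscosity. Section 5 is devoted to estimates that are independent of the damping, which is removed in Section 6.

\section{Preliminaries}

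We set $U_T=(0,T)\times U$, and $\iint$ denotes integration in $t$ and $x$. Spaces such as $L^2(0,T;H^1)$ are abbreviated to $L^2H^1$. The letter $C$ denotes constants that depend on $T$, $U$, the coefficients, the data and any fixed test function, but not on the approximation parameters unless this is indicated. We fix a smooth, concave, nondecreasing function $T_1$ with $T_1(z)=z$ on $[0,1]$ and $T_1=2$ on $[3,\infty)$, and put $T_k(z)=kT_1(z/k)$ for $k>0$. A function $g\in C^1[0,\infty)$ is called \emph{admissible} if $g'$ has compact support.

The total energy and the dissipation are
\[
\E=\int_U\Big(\frac12\rho|u|^2+\frac{\rho^\gamma}{\gamma-1}+\mathcal F(Q)\Big)dx,\qquad
\mathcal D=\int_U\big(\A\nabla u:\nabla u+\Gamma|\H|^2\big)dx .
\]
For $Q\in S_0$, the map $\SS(Q)$ takes values in $S_0$. Direct computation gives
\begin{equation}\label{structure}
\sigma=-\SS(Q)^*\H,\qquad\nabla\cdot\big(L\nabla Q\odot\nabla Q-\mathcal F(Q)I_3\big)=\H:\nabla Q,
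\end{equation}
where $(\H:\nabla Q)_i=\H:\partial_iQ$. Moreover
\begin{equation}\label{growth}
|\SS(Q)|\le C(1+|Q|^2),\qquad|\sigma+\sigma^T|\le C|\xi|(1+|Q|^2)|\H| .
\end{equation}

\begin{proposition}\label{energylaw}
Smooth solutions of \eqref{mass}--\eqref{IBC} satisfy $\frac{d}{dt}\E+\mathcal D=0$.
\end{proposition}
\begin{proof}
Multiply \eqref{mom} by $u$, \eqref{Qeq} by $-\H$ and \eqref{mass} by $\frac{\gamma}{\gamma-1}\rho^{\gamma-1}$, integrate, and add. By \eqref{structure}, the terms $\H:(u\cdot\nabla Q)$ and $\H:\SS(Q)\nabla u$ cancel.
\end{proof}

Since $c>0$, we have $\mathcal F(Q)\ge\frac L2|\nabla Q|^2+\frac c8|Q|^4-C$. A bound on the energy thus controls $Q$ in $L^\infty H^1$, and hence $\H-L\Delta Q$ in $L^\infty L^2$. Elliptic regularity and the Gagliardo--Nirenberg and Agmon inequalities give the following.

\begin{corollary}\label{Qbounds}
If $Q=Q_0$ on $\partial U$, then bounds on $\sup_t\E$ and $\int_0^T\mathcal D\,dt$ imply bounds for $Q$ in $L^\infty H^1\cap L^2H^2\cap L^{10}(U_T)\cap L^4L^\infty$ and for $\nabla Q$ in $L^{10/3}(U_T)$.
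\end{corollary}

We say that an equation $F_t+\nabla\cdot(Fu)=G$ holds \emph{up to the boundary} if its weak form, with the initial term, holds for all test functions in $C^1_c([0,T)\times\ov U)$. Equivalently, it holds in $\R^3$ after extension by zero. We shall use two known results.

\begin{lemma}[DiPerna--Lions \cite{DL}]\label{DLlemma}
Let $u\in L^2H^1_0$, $F\in L^2(U_T)$ and $G\in L^1(U_T)$. Suppose that $F_t+\nabla\cdot(Fu)=G$ up to the boundary, with initial value $F_0\in L^2(U)$. If $\Psi\in C^1$ has bounded derivative, then
\[
\Psi(F)_t+\nabla\cdot(\Psi(F)u)=\Psi'(F)G+\big(\Psi(F)-F\Psi'(F)\big)\dv u
\]
up to the boundary, with initial value $\Psi(F_0)$.
\end{lemma}

\begin{lemma}[Brenier \cite{Br}, McCann \cite{Mc}]\label{Brenier}
Let $Z$ be a compactly supported probability density on $\R^3$. There is a convex $\Phi:\R^3\to\R$ with $|\nabla\Phi|\le1$ whose pointwise (Alexandrov) Hessian satisfies $\det D^2\Phi=\frac{4\pi}{3}Z$ a.e.\ on $\{Z>0\}$.
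\end{lemma}

\begin{definition}\label{def}
A triple $(\rho,u,Q)$ is a finite energy weak solution of \eqref{mass}--\eqref{IBC} on $(0,T)$ if the following conditions hold.
\begin{itemize}
\item $0\le\rho\in L^\infty L^\gamma$, $u\in L^2H^1_0$, $\rho|u|^2\in L^\infty L^1$, and $Q\in L^\infty H^1\cap L^2H^2$, with $Q\in S_0$ a.e.\ and $Q=Q_0$ on $\partial U$.
\item Equations \eqref{mom} and \eqref{Qeq} hold, with their initial terms, for all test functions in $C_c^\infty([0,T)\times U)$.
\item Equation \eqref{mass} holds up to the boundary, and so does
\[
g(\rho)_t+\nabla\cdot(g(\rho)u)+\big(\rho g'(\rho)-g(\rho)\big)\dv u=0
\]
for every admissible $g$, with initial values $\rho_0$ and $g(\rho_0)$.
\item $\E(t)+\int_0^t\mathcal D\le\E_0$ for a.e.\ $t$, where $\E_0$ is the energy of the data.
\end{itemize}
\end{definition}

Our main result is the following.

\begin{theorem}\label{main}
Assume \eqref{data} and \eqref{visc}. Let $\xi\in\R$ and $\gamma\ge4/3$, or let $\xi=0$ and $\gamma>9/8$. Then for every $T>0$ the problem \eqref{mass}--\eqref{IBC} has a finite energy weak solution on $(0,T)$. If $\gamma>3/2$, this solution also satisfies $\frac{d}{dt}\E+\mathcal D\le0$ in the sense of distributions on $(0,T)$.
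\end{theorem}

If $\xi=0$ and $Q_0=0$, the construction below gives $Q\equiv0$. Hence we also obtain:

\begin{corollary}
For every $\gamma>9/8$ and every viscosity \eqref{visc}, the compressible Navier--Stokes equations in $U$ with the no-slip condition have a finite energy weak solution on $(0,T)$ for all finite energy data.
\end{corollary}

\begin{remark}
One would like to have the theorem for all $\xi$ and all $\gamma>1$, and we do not prove this. The range $1<\gamma\le9/8$ is open even without $Q$, and for $\xi\ne0$ we do not cover $9/8<\gamma<4/3$. For $\gamma\le3/2$ we obtain the energy inequality only in integrated form, because we do not exclude concentration of kinetic energy on $\partial U$.
\end{remark}

\section{The Faedo--Galerkin approximation}

\subsection{Approximate solutions}

Let $\delta,\eps\in(0,1)$ and $\beta=\gamma+3$. We consider
\begin{align}
\rho_t+\nabla\cdot(\rho u)&=\delta(1-\rho^\beta),\label{A1}\\
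(\rho u)_t+\nabla\cdot(\rho u\otimes u)+\nabla P&=\nabla\cdot\Sigma+f-\eps\Delta^4u,\label{A2}\\
Q_t+u\cdot\nabla Q-\SS_\delta\nabla u&=\Gamma\H,\label{A3}
\end{align}
where
\[
\SS_\delta=\SS\Big(\frac{Q}{1+\delta|Q|}\Big),\qquad\Sigma=\A\nabla u-\SS_\delta^*\H,\qquad f=-\H:\nabla Q-\delta\rho^\beta u-\delta|u|^6u .
\]
The bounds \eqref{growth} remain valid for $\SS_\delta$ and $-\SS_\delta^*\H$. We seek $u(t)$ in the space $V=\{v\in H^4(U):v=\Delta v=0\text{ on }\partial U\}$, and the last term of \eqref{A2} stands for the bilinear form $\eps\int\Delta^2u\cdot\Delta^2\psi$ on $V$. A damping of the density is also used in \cite{BB1}.

We keep $Q_0$ unchanged. We choose $0<\rho_{0,\delta}\in C^\infty(\ov U)$ and $u_{0,\delta}\in C_c^\infty(U)$ with $\delta\rho_{0,\delta}^{\beta-1}\le1$ such that, as $\delta\to0$,
\[
\rho_{0,\delta}\to\rho_0\ \text{ in }L^\gamma,\qquad\sqrt{\rho_{0,\delta}}\,u_{0,\delta}\to q_0/\sqrt{\rho_0}\ \text{ in }L^2 .
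\]
The corresponding energy $\E_{0,\delta}$ tends to $\E_0$.

Let $X_N\subset V$ be spanned by the first $N$ eigenfunctions of the Dirichlet Laplacian, and let $u\in C([0,T];X_N)$. Equation \eqref{A1} is solved along characteristics. Its solution satisfies
\begin{equation}\label{char}
\|\rho\|_{L^\infty W^{1,\infty}}+\|1/\rho\|_{L^\infty(U_T)}\le C\big(\delta,\|u\|_{L^1W^{2,\infty}}\big).
\end{equation}
Equation \eqref{A3} is a semilinear heat equation in $S_0$ whose nonlinearity is locally Lipschitz from $H^1$ to $L^2$. It has a unique local solution in $H^1L^2\cap L^2H^2$ with the data \eqref{IBC}. Both $\rho$ and $Q$ depend on $u$ in a locally Lipschitz way. As in \cite[Section 2]{FNP}, the contraction principle therefore solves the projection of \eqref{A2} onto $X_N$ for a short time, with the projection of $u_{0,\delta}$ as initial velocity.

The computation of Proposition \ref{energylaw} now gives
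\begin{equation}\label{Aenergy}
\frac{d}{dt}\E+\mathcal D+\frac\delta2\int_U\big(|u|^8+\rho^\beta|u|^2+\rho^{\beta+\gamma-1}\big)dx+\eps\|\Delta^2u\|_{L^2}^2\le C\delta .
\end{equation}
Together with \eqref{char}, this bounds $u(t)$ in $X_N$ and $Q(t)$ in $H^1$. So the solution $(\rho_N,u_N,Q_N)$ exists on $[0,T]$.

\subsection{Passing to the limit}

By \eqref{Aenergy}, $u_N$ is bounded in $L^2V\subset L^2W^{2,\infty}$ and in $L^8(U_T)$. By \eqref{char} and \eqref{A1}, a subsequence of $\rho_N$ converges uniformly to a positive limit. Corollary \ref{Qbounds} bounds $u_N\cdot\nabla Q_N$, and hence $\partial_tQ_N$, in $L^2(U_T)$. Thus $Q_N\to Q$ in $L^2H^1$ by the Aubin--Lions--Simon lemma \cite{Si}. The projection of $\rho_Nu_N$ onto $X_N$ is bounded in $L^2(U_T)$ and its time derivative is bounded in $L^1V'$, so it converges in $L^2H^{-1}$. Pairing it with $u_N$ gives $\iint\rho_N|u_N|^2\to\iint\rho|u|^2$, whence $u_N\to u$ in $L^2(U_T)$. We can now pass to the limit in every term.

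From now on \eqref{Aenergy} is understood as tested against nonnegative functions in $C_c^1[0,T)$, with initial energy $\E_{0,\delta}$.

\begin{proposition}\label{level0}
The system \eqref{A1}--\eqref{A3} has a solution with $u\in L^2V$ and $\rho,1/\rho\in L^\infty W^{1,\infty}$ which satisfies \eqref{Aenergy} and
\begin{equation}\label{damp}
\|\delta\rho^{\beta-1}\|_{L^2(U_T)}\le C,\qquad\|1/\rho\|_{L^2(U_T)}\le C(\delta).
\end{equation}
\end{proposition}
\begin{proof}
Only \eqref{damp} remains to be proved. The functions $F_1=\delta\rho^{\beta-1}$ and $F_2=1/\rho$ satisfy
\begin{align*}
\partial_tF_1+\nabla\cdot(F_1u)+(\beta-1)F_1^2&=-(\beta-2)F_1\dv u+(\beta-1)\delta^2\rho^{\beta-2},\\
\partial_tF_2+\nabla\cdot(F_2u)+\delta F_2^2&=2F_2\dv u+\delta\rho^{\beta-2}.
\end{align*}
Integrate over $U_T$, and use $\delta\rho^{\beta-2}\le1+F_1$ and Young's inequality.
\end{proof}

\section{Vanishing artificial viscosity}

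In this section $\delta$ is fixed and $\eps\to0$. We pass to subsequences without comment, and bars denote weak limits.

\subsection{Estimates independent of the viscosity}

The solutions $(\rho_\eps,u_\eps,Q_\eps)$ of Proposition \ref{level0} obey the following uniform bounds on $U_T$:
\begin{equation}\label{epsbounds}
\rho_\eps\in L^{2\gamma+4},\qquad u_\eps\in L^8,\qquad\nabla Q_\eps\in L^{10/3},\qquad\nabla u_\eps,\ \H_\eps,\ \partial_tQ_\eps,\ 1/\rho_\eps\in L^2 .
\end{equation}
Consequently $P_\eps$, $\Sigma_\eps$ and $\rho_\eps u_\eps\otimes u_\eps$ are bounded in $L^2$, $\rho_\eps^\beta$ is bounded in $L^{3/2}$, and $f_\eps$ is bounded in $L^{8/7}$. As before, $Q_\eps\to Q$ in $L^2H^1$.

By \eqref{A1} and \eqref{A2}, $\rho_\eps$ and $\rho_\eps u_\eps$ converge strongly in $L^2H^{-1}$. Pairing them with $u_\eps$ shows that $\ov{\rho u}=\rho u$ and that $\iint\rho_\eps|u_\eps-u|^2\to0$. The bound on $1/\rho_\eps$ then gives
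\[
u_\eps\to u\quad\text{in }L^p(U_T)\ \text{ for all }p<8 .
\]
So the limit solves \eqref{A1}--\eqref{A3} with $\eps=0$, and with $\ov P$ and $\ov{\rho^\beta}$ in place of $P$ and $\rho^\beta$.

\subsection{The local energy balance}

\begin{lemma}\label{sign0}
We have $\ov{P\dv u}\ge\ov P\dv u$ a.e.\ in $U_T$.
\end{lemma}
\begin{proof}
Let $0\le\phi\in C_c^\infty(U_T)$, and let a prime denote translation by $h$ in time. Integrate \eqref{A2} and \eqref{A1} over $(t,t+h)$. Test the first with $\phi(u+u')/2h$ and the second with $\phi\,u\cdot u'/2h$, subtract, and use
\[
(\rho'u'-\rho u)\cdot(u+u')-(\rho'-\rho)\,u\cdot u'=\rho'|u'|^2-\rho|u|^2 .
\]
By \eqref{epsbounds} every term has a limit as $h\to0$. Adding \eqref{A3} tested with $-\phi\H$, we obtain
\[
\iint\phi P\dv u=\iint\phi\Big(\A\nabla u:\nabla u+\Gamma|\H|^2+\delta|u|^8+\frac\delta2(1+\rho^\beta)|u|^2\Big)+\eps\iint\Delta^2u\cdot\Delta^2(\phi u)+\mathcal R,
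\]
where
\[
\mathcal R=\iint\Big(-\phi_t\big(\tfrac12\rho|u|^2+\mathcal F(Q)\big)-\tfrac12\rho|u|^2u\cdot\nabla\phi+(\Sigma-PI_3):(u\otimes\nabla\phi)+LQ_t:(\nabla\phi\cdot\nabla)Q\Big).
\]
This identity holds for $(\rho_\eps,u_\eps,Q_\eps)$. By the same proof it holds for the limit, with $\eps=0$, $\ov P$ and $\ov{\rho^\beta}$.

Now $\mathcal R$ and $\iint\phi\rho^\beta|u|^2$ pass to the limit, because $u_\eps$ and $\nabla Q_\eps$ converge strongly. The other terms of the first integral on the right are weakly lower semicontinuous. The term with $\eps$ is at least $-C\eps\|u_\eps\|_{L^2H^4}\|u_\eps\|_{L^2H^3}\ge-C\eps^{1/6}$, by interpolation between $H^1$ and $H^4$. Comparing the two identities proves the lemma.
\end{proof}

\subsection{Strong convergence of density}

We argue as in \cite{BB1}. The equation for $\rho_\eps^\gamma$ gives, up to the boundary,
\[
\ov P_t+\nabla\cdot(\ov Pu)=-(\gamma-1)\ov{P\dv u}+\gamma\delta\big(\ov{\rho^{\gamma-1}}-\ov{\rho^{\beta+\gamma-1}}\big).
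\]
The right side belongs to $L^1$ by \eqref{epsbounds}. Put $\hat\rho=\ov P^{1/\gamma}$. Jensen's inequality gives
\[
\rho\le\hat\rho,\qquad\ov{\rho^{\gamma-1}}\le\hat\rho^{\gamma-1},\qquad\ov{\rho^{\beta+\gamma-1}}\ge\hat\rho^{\gamma-1}\,\ov{\rho^\beta}.
\]
Apply Lemma \ref{DLlemma} with $\Psi(y)=(y+h)^{1/\gamma}$, use Lemma \ref{sign0}, and let $h\to0$. Since $\Psi-\gamma y\Psi'\to0$ uniformly, we find for a.e.\ $t$ that
\[
\int_U\hat\rho(t)\,dx\le\int_U\rho_{0,\delta}\,dx+\delta\int_0^t\!\!\int_U\big(1-\ov{\rho^\beta}\big)=\int_U\rho(t)\,dx .
\]
Hence $\ov{\rho^\gamma}=\rho^\gamma$, and $\rho_\eps\to\rho$ strongly in $L^\gamma(U_T)$. The energies converge in $L^1(0,T)$, so \eqref{Aenergy} passes to the limit. We have proved the following.

\begin{proposition}\label{level1}
For each $\delta$, the system \eqref{A1}--\eqref{A3} with $\eps=0$ has a weak solution with the regularity \eqref{epsbounds} which satisfies \eqref{Aenergy} and \eqref{damp}. For admissible $g$, the function $F=g(\rho)1_U$ satisfies
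\begin{equation}\label{renorm}
F_t+\nabla\cdot(Fu)=G:=\Big(\big(g(\rho)-\rho g'(\rho)\big)\dv u+\delta(1-\rho^\beta)g'(\rho)\Big)1_U
\end{equation}
in $\R^3$, with initial value $g(\rho_{0,\delta})1_U$.
\end{proposition}

\section{Estimates independent of the damping}

Throughout this section $(\rho,u,Q)$ is a solution from Proposition \ref{level1}, and \eqref{range} holds. We extend $\rho$ and $u$ by zero outside $U$. The energy, $\int_0^T\mathcal D\,dt$ and the norms in Corollary \ref{Qbounds} are bounded uniformly in $\delta$. By \eqref{growth} and \eqref{Aenergy},
\begin{equation}\label{unif}
\|\Sigma\|_{L^{10/7}(U_T)}+\|\Sigma\|_{L^2L^1}+\|f\|_{L^1(U_T)}\le C,\qquad\iint_{U_T}\delta\big(\rho^\beta+\rho^\beta|u|+|u|^7\big)\to0\quad\text{as }\delta\to0 .
\end{equation}
By \eqref{damp}, the functions in \eqref{renorm} satisfy
\begin{equation}\label{FG}
\|F\|_{L^\infty}+\|G\|_{L^2}\le C\|g\|_*,\qquad\|g\|_*:=\sup_{z\ge0}\big(|g(z)|+(1+z)|g'(z)|\big).
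\end{equation}

\subsection{The momentum estimate}

\begin{proposition}\label{momentum}
There is $\alpha\in(0,1)$ such that $\|\zeta\rho u\|_{L^2(0,T;H^{-\alpha}(\R^3))}\le C$ for every $\zeta\in C_c^\infty(U_T)$.
\end{proposition}

\begin{proof}
We may assume that $0\le\zeta\le1$. Put $\varrho=\zeta\rho$ and $m=\varrho u$. Let $\eta\ge0$ be an even mollifier supported in the unit ball, and let $0\le\tilde\eta\in C_c^\infty(\R^3)$ satisfy $\tilde\eta\ge\max\eta$ on the ball of radius $2$. For $r\in(0,1]$ write $\eta_r=r^{-3}\eta(\cdot/r)$, and similarly for $\tilde\eta$. With convolutions in $x$, set
\[
m_r=\eta_r*m,\qquad W=\eta_r*|m_r|,\qquad\widetilde W=\tilde\eta_r*|m_r| .
\]
Then $W(t,x)\le\widetilde W(t,x')$ whenever $|x-x'|\le r$. Define
\[
\ell=\max\{1,6-4\gamma\},\qquad s=\frac{4\gamma+\ell}{2\gamma+2},\qquad q=\frac{4\gamma+\ell}{3},\qquad Y=\int_0^T\|m_r\|_{L^s}^q\,dt<\infty .
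\]
Note that $1<s<2\le q$. If $\ell>1$, then $\ell<3/2$, $q=2$ and $3/s=\gamma+1$.

\medskip\noindent\emph{Step 1: a weight.} For $v\in\R^3$ with $|v|\le1$, let $Z_v(y)=\sup_t\widetilde W(t,y+tv)^\ell$. We claim that
\begin{equation}\label{weight}
\int_{\R^3}Z_v\,dy\le\mathcal N:=Cr^{-1-(\ell-1)(\gamma+1)}(1+Y)^{(\ell-1)/2}.
\end{equation}
Indeed, \eqref{A2} and \eqref{unif} give
\[
\|(\partial_t+v\cdot\nabla)m_r\|_{L^1}\le r^{-1}\Theta(t)+\|f(t)\|_{L^1},
\]
with $\Theta$ bounded in $L^2(0,T)$. Since $m$ vanishes near $t=0$, integration along the lines $t\mapsto y+tv$ yields
\[
\int Z_v\,dy\le C\int_0^T\|\widetilde W\|_{L^\infty}^{\ell-1}\big(r^{-1}\Theta+\|f\|_{L^1}\big)\,dt .
\]
This proves \eqref{weight} if $\ell=1$. If $\ell>1$, we use $\|\widetilde W\|_{L^\infty}\le Cr^{-\gamma-1}\|m_r\|_{L^s}$ and H\"older's inequality in the term with $\Theta$. In the term with $f$ we use $\|\widetilde W\|_{L^\infty}\le Cr^{-3}$ and $(\ell-1)(2-\gamma)\le1$.

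\medskip\noindent\emph{Step 2: the test field.} We may assume that $m_r\not\equiv0$. Apply Lemma \ref{Brenier} to $Z_v/\int Z_v$, and put $\psi=\eta_r*\nabla\Phi$. Then $\nabla\psi$ is symmetric and nonnegative, and
\begin{equation}\label{psibounds}
|\psi|\le1,\qquad|\nabla\psi|\le C\min\{r^{-1},\dv\psi\}.
\end{equation}
The distributional Hessian of $\Phi$ dominates its pointwise Hessian, and $\det^{1/3}$ is concave and increasing on nonnegative matrices. Hence
\begin{equation}\label{detlower}
\det\nabla\psi(x-tv)\ge W(t,x)^\ell/\mathcal N .
\end{equation}
By \eqref{A1} and \eqref{A2}, the relative velocity $w=u-v$ satisfies
\[
(\rho w)_t+\nabla\cdot(\rho w\otimes u)+\nabla P=\nabla\cdot\Sigma+f-\delta(1-\rho^\beta)v .
\]
We test this with $\zeta(t,x)\psi(x-tv)$. Since $(\partial_t+u\cdot\nabla)[\psi(x-tv)]=(\nabla\psi)w$ and $|\psi|\le1$,
\begin{equation}\label{virial}
\iint\zeta(\rho w\otimes w+PI_3):\nabla\psi(x-tv)\le C+\iint\zeta\Sigma:\nabla\psi(x-tv).
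\end{equation}
For nonnegative symmetric matrices, $A:B\ge3(\det A\det B)^{1/3}$. Also $\det(\rho w\otimes w+PI_3)\ge\rho|w|^2P^2$ and $\zeta P\ge\varrho^\gamma$. So by \eqref{detlower} the left side of \eqref{virial} is at least
\[
\mathcal N^{-1/3}\iint\big(\varrho^{1+2\gamma}|u-v|^2W^\ell\big)^{1/3}.
\]

\medskip\noindent\emph{Step 3: the stress.} Only the symmetric part of $\Sigma$ enters \eqref{virial}. We write $\zeta$ times this part as $\Sigma_1+\Sigma_2$.

If $\xi=0$, we take $\Sigma_2=0$. Then $\|\Sigma_1\|_{L^2}\le C$ by \eqref{growth}.

If $\xi\ne0$, we let $\Sigma_2$ be the elastic contribution at the times in $J=\{t:\|Q(t)\|_{L^\infty}^2>r^{-1/4}\}$. Then $\|\Sigma_1\|_{L^2}\le Cr^{-1/4}$, and $|J|\le Cr^{1/2}$ because $Q$ is bounded in $L^4L^\infty$. By \eqref{psibounds}, an integration by parts and the bound for $Q$ in $L^\infty H^1$,
\[
\int\zeta^2(1+|Q|^2)^2|\nabla\psi(x-tv)|^2dx\le\frac Cr\int\big|\nabla\big(\zeta^2(1+|Q|^2)^2\big)\big|\,dx\le\frac Cr .
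\]
Therefore $\Sigma_2$ contributes at most $Cr^{-1/2}\int_J\|\H\|_{L^2}dt\le Cr^{-1/4}$ to \eqref{virial}.

In both cases the contribution of $\Sigma_1$ is $\int\Sigma_1^v:\nabla\psi\,dy$, where $\Sigma_1^v(y)=\int\Sigma_1(t,y+tv)\,dt$ is supported in a fixed ball. Let $\chi\in C_c^\infty(\R^3)$ equal $1$ on that ball. By \eqref{psibounds},
\[
\|\nabla(\chi\psi)\|_{L^1}\le C,\qquad\|\nabla(\chi\psi)\|_{L^2}^2\le C/r .
\]
It follows that $\|\chi\psi(\cdot+y)-\chi\psi\|_{L^2}^2\le C\min\{|y|^2/r,|y|,1\}$. Integration against $|y|^{-4}dy$ gives $\|\chi\psi\|_{\dot H^{1/2}}^2\le C\log(2/r)$, and so
\[
\Big|\int\Sigma_1^v:\nabla\psi\,dy\Big|\le C\sqrt{\log(2/r)}\,\|\Sigma_1^v\|_{\dot H^{1/2}} .
\]
The Fourier transform of $\Sigma_1^v$ at $\kk$ equals the space-time Fourier transform of $\Sigma_1$ at $(-v\cdot\kk,\kk)$. Integrating first in the component of $v$ along $\kk$, we get the averaging estimate (compare \cite{GLPS})
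\[
\int_{|v|\le1}\|\Sigma_1^v\|_{\dot H^{1/2}}^2\,dv\le C\|\Sigma_1\|_{L^2}^2 .
\]

For each $v$ we now have an inequality that no longer involves $\psi$, and we integrate it over $|v|\le1$. At each point, $|u-v|\ge|u|$ for at least half of these $v$. Thus
\begin{equation}\label{CI}
\int_0^T\mathcal I(t)\,dt\le C\mathcal N^{1/3}K_r,\qquad\mathcal I(t):=\int\big(\varrho^{1+2\gamma}|u|^2W^\ell\big)^{1/3}dx,
\end{equation}
where $K_r=\sqrt{\log(2/r)}$ if $\xi=0$, and $K_r=r^{-1/4}\sqrt{\log(2/r)}$ otherwise.

\medskip\noindent\emph{Step 4: conclusion.} Since $0<s-1<1$, Jensen's inequality gives
\[
\|m_r\|_{L^s}^s=\int m\cdot\eta_r*\big(|m_r|^{s-2}m_r\big)\,dx\le\int|m|W^{s-1}dx .
\]
By the definition of $s$,
\[
|m|W^{s-1}=\Big[\big(\varrho^{1+2\gamma}|u|^2W^\ell\big)^{1/3}\Big]^{\frac{3}{4\gamma}}\big[\varrho|u|^2\big]^{\frac{2\gamma-1}{4\gamma}}\big[W^s\big]^{\frac{\gamma-1}{2\gamma}},
\]
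and the three outer exponents add up to one. We use H\"older's inequality, the energy bound and $\|W\|_{L^s}\le\|m_r\|_{L^s}$ to obtain $\|m_r\|_{L^s}^q\le C\mathcal I(t)$. Hence $Y\le C\mathcal N^{1/3}K_r$ by \eqref{CI}. Inserting \eqref{weight}, we find
\[
Y^{1/q}\le C\big(K_r^3r^{-1}\big)^{\frac1{4\gamma+1}}\ \text{ if }\ell=1,\qquad
Y^{1/q}\le C\big(K_r^3r^{-(6+\gamma-4\gamma^2)}\big)^{\frac1{4\gamma+1}}\ \text{ if }\ell>1 .
\]
Next, $\|\eta_r*m_r\|_{L^2}\le Cr^{-(3/s-3/2)}\|m_r\|_{L^s}$. The exponent $3/s-3/2$ equals $9/(8\gamma+2)$ in the first case and $\gamma-1/2$ in the second. In both cases we arrive at
\[
\|\eta_r*\eta_r*m\|_{L^2L^2}\le C\big(K_r^3\,r^{-11/2}\big)^{\frac1{4\gamma+1}} .
\]
Up to a logarithm, the right side is $Cr^{-\alpha_0}$, where
\[
\alpha_0=\frac{11}{8\gamma+2}\ \text{ if }\xi=0,\qquad\alpha_0=\frac{25}{16\gamma+4}\ \text{ if }\xi\ne0 .
\]
By \eqref{range}, $\alpha_0<1$. Since $\hat\eta(\kk)\ge1/2$ for $|\kk|\le1$, summation over dyadic $r$ proves the proposition for every $\alpha\in(\alpha_0,1)$.
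\end{proof}

\subsection{Density estimates}

For a smooth even function $\mathsf a$ on the unit sphere, $\mathsf a(D)$ denotes the Fourier multiplier with symbol $\mathsf a(\omega)$, $\omega=\kk/|\kk|$. It is bounded on $H^{-1}$ and on $L^p$ for $1<p<\infty$. Fix a radial $\theta\in C_c^\infty(\R^3)$ equal to $1$ near the origin, and let $\Pi_h=1-\theta(hD)$.

\begin{lemma}\label{high}
Let $e:\mathbb S^2\to\R^3$ be smooth and odd, and put $E(\omega)=e(\omega)\otimes\omega$. Let $\phi\in C_c^\infty(U_T)$, let $g$ be admissible, and let $F=g(\rho)1_U$. Then for $0<h\le1$,
\begin{align}
\Big|\iint\phi\,(PI_3-\Sigma):E(D)\Pi_hF\Big|&\le C\|g\|_*h^{1-\alpha},\label{high1}\\
\Big|\iint\phi\,(\Gamma\H+\SS_\delta\nabla u)\,\mathsf a(D)\Pi_hF\Big|&\le C\|g\|_*h .\label{high2}
\end{align}
\end{lemma}

\begin{proof}
Assume $\|g\|_*=1$. Let $\mathcal K$ be the multiplier with symbol $-ie(\omega)|\kk|^{-1}(1-\theta(h\kk))$, so that $\nabla\mathcal KF=E(D)\Pi_hF$. A dyadic decomposition gives
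\[
\mathcal KF=\sum_r\mathcal K_r*F,\qquad\mathcal K_r=r^{-2}\mathcal K_1(\cdot/r),
\]
where $r$ runs over $2^{-j}h$, $j\ge0$, and $\mathcal K_1$ is a Schwartz function. In particular $|\mathcal KF|\le Ch$. By \eqref{renorm},
\[
(\partial_t+u\cdot\nabla)(\mathcal K_r*F)(x)=\mathcal K_r*G(x)+\int\partial_j\mathcal K_r(x-y)\big(u_j(x)-u_j(y)\big)F(y)\,dy .
\]
Recall that $\|u-u(\cdot-y)\|_{L^2}\le|y|\|\nabla u\|_{L^2}$. So at each time the right side has $L^2$ norm at most $Cr(\|G\|_{L^2}+\|\nabla u\|_{L^2})$, and its gradient has $L^2$ norm at most $C(\|G\|_{L^2}+\|\nabla u\|_{L^2})$. Interpolating, summing over $r$ and using \eqref{FG}, we get
\[
\|(\partial_t+u\cdot\nabla)\mathcal KF\|_{L^2H^\alpha}\le Ch^{1-\alpha}.
\]
The field $\phi\,\mathcal KF$ is bounded and lies in $H^1(U_T)$. By \eqref{epsbounds} it is therefore a valid test function in \eqref{A2}. The term $\iint\phi\rho u\cdot(\partial_t+u\cdot\nabla)\mathcal KF$ is $O(h^{1-\alpha})$ by Proposition \ref{momentum}. The terms containing $f$ or derivatives of $\phi$ are $O(h)$. What remains is \eqref{high1}.

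For \eqref{high2}, write $\mathcal M=\mathsf a(D)\Pi_h$. This operator is self-adjoint, and $\|\mathcal Mv\|_{L^p}\le Ch\|\nabla v\|_{L^p}$ for $1<p<\infty$. By \eqref{A3} and \eqref{renorm}, the integral in \eqref{high2} equals
\[
\iint\Big(F\,\mathcal M(\phi\,u\cdot\nabla Q)-F\,\mathcal M(\phi_tQ)-G\,\mathcal M(\phi Q)-Fu\cdot\nabla\mathcal M(\phi Q)\Big).
\]
Each term is $O(h)$, because $Q$ is bounded in $L^2H^2$ and $u\cdot\nabla Q$ is bounded in $L^1W^{1,3/2}$.
\end{proof}

\begin{lemma}\label{pressure}
There is $p_0>1$ such that $P$ is bounded in $L^{p_0}_{\rm loc}(U_T)$, uniformly in $\delta$.
\end{lemma}
\begin{proof}
For $R\ge1$ take $g(z)=g_1(z/R)$, where $g_1$ is smooth and nondecreasing, vanishes on $[0,1]$ and equals $1$ on $[2,\infty)$. Then $\|g\|_*\le C$ and $\|F\|_{L^\infty L^1}\le C/R$. Hence $|\theta(hD)F|\le Ch^{-3}R^{-1}$ and $\|F\|_{L^{10/3}}\le CR^{-3/10}$. We use \eqref{high1} with $e=\omega$ and $\phi\ge0$. Since $\tr E=1$, \eqref{unif} gives
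\[
\iint_{\{\rho\ge2R\}}\phi P\le C\big(h^{-3}R^{-1}+R^{-3/10}+h^{1-\alpha}\big).
\]
For $h=R^{-1/4}$, the right side is bounded by a negative power of $R$. Summation over dyadic $R$ completes the proof.
\end{proof}

\section{Vanishing artificial damping}

Let $\delta_n\to0$, and let $(\rho_n,u_n,Q_n)$ be the corresponding solutions. By \eqref{A3}, $\partial_tQ_n$ is bounded in $L^2L^{6/5}$. After extraction,
\[
u_n\rightharpoonup u\ \text{ in }L^2H^1_0,\qquad\H_n\rightharpoonup\H\ \text{ in }L^2(U_T),\qquad Q_n\to Q\ \text{ in }L^2H^1\cap L^8(U_T).
\]
Thus $\SS_{\delta_n}\to\SS(Q)$ in $L^4(U_T)$, the field $\H$ is the molecular field of $Q$, and \eqref{Qeq} holds.

We may assume that $\rho_n$ generates a Young measure on $U_T$. For a function $g$ of $z\ge0$, we denote by $\ov g$ and $\Var(g)$ its mean and variance with respect to this measure. We regard $P$ as the function $z^\gamma$. The weak limit of $\rho_n$ is $\rho=\ov z$, and $\ov P\in L^\infty L^1$. By Lemma \ref{pressure}, $P_n\rightharpoonup\ov P$ in $L^1_{\rm loc}(U_T)$. Let $\dd\in L^1(U_T)$ be the absolutely continuous part of the limit, in the sense of measures, of $|\nabla u_n|^2+|\H_n|^2$.

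Only countably many functions $g$ and symbols $\mathsf a$ are used below. We may therefore assume that all the weak limits which occur exist along one subsequence.

For admissible $g$, put $F_n=g(\rho_n)1_U$ and $\varphi_n=F_n-\ov g\,1_U$. By \eqref{renorm}, $\partial_tF_n$ is bounded in $L^2H^{-1}$, so
\begin{equation}\label{Hminus}
\varphi_n\to0\quad\text{in }L^2(0,T;H^{-1}(\R^3)).
\end{equation}
Let $\Cov(g)$ denote the weak limit of $\varphi_n\dv u_n$. Passing to the limit in \eqref{renorm}, we get
\begin{equation}\label{limren}
\ov g_t+\nabla\cdot(\ov gu)=\ov{(g-zg')}\,\dv u-\Cov(zg'-g)
\end{equation}
up to the boundary, with initial value $g(\rho_0)$. We use this only when $zg'-g$ is also admissible.

\subsection{The effective viscous flux}

The next lemma replaces the weak continuity of the effective viscous flux.

\begin{lemma}\label{flux}
For admissible $g$, the following inequalities hold a.e.\ in $U_T$, with $C$ independent of $g$:
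\begin{align}
\Var(P)&\le C(1+|\xi||Q|^2)^2\,\dd,\label{var}\\
|\Cov(g)|&\le C\Var(g)^{1/2}\dd^{1/2},\label{covabs}\\
\Cov(g)&\ge-C\Var(g)^{1/2}\Var(P-g)^{1/2}.\label{covsign}
\end{align}
\end{lemma}

\begin{proof}
The sequence $\mathsf a(D)\varphi_n$ is bounded in $L^p$ for $1<p<\infty$, and tends to zero in $L^2H^{-1}$. If $v_n$ is bounded in $L^p_{\rm loc}(U_T)$ for some $p>1$, we write $\langle\mathsf a,v\rangle$ for the weak $L^1_{\rm loc}$ limit of $v_n\,\mathsf a(D)\varphi_n$. For matrices we write $\langle E:v\rangle=\sum_{i,j}\langle E_{ij},v_{ij}\rangle$. Coefficients that depend on the limit $Q$ are applied after the weak limit has been taken.

\medskip\noindent\emph{Step 1: pointwise bounds.} For $\phi\in C_c^\infty(U_T)$, the commutator $[\mathsf a(D),\phi]$ is bounded from $H^{-1}$ to $L^2$. By \eqref{Hminus}, $[\mathsf a(D),\phi]\varphi_n\to0$ in $L^2$; this is the localization principle behind H-measures \cite{Ta}. Plancherel's theorem applied to $\phi\varphi_n$ now shows two things. First, the weak limit of $|\mathsf a(D)\varphi_n|^2$ is at most $\|\mathsf a\|_\infty^2\Var(g)$. Second,
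\begin{equation}\label{pos}
\langle\mathsf a,g(\rho)\rangle\ge0\quad\text{if }\mathsf a\ge0 .
\end{equation}
We apply Young's inequality to the products, pass to the limit, take absolutely continuous parts and optimize. This gives
\begin{align}
|\langle\mathsf a,\nabla u\rangle|+|\langle\mathsf a,\H\rangle|&\le C\|\mathsf a\|_\infty\Var(g)^{1/2}\dd^{1/2},\label{CS1}\\
|\langle\mathsf a,g_1(\rho)\rangle|&\le\|\mathsf a\|_\infty\Var(g)^{1/2}\Var(g_1)^{1/2}\label{CS2}
\end{align}
for bounded continuous $g_1$. In \eqref{CS2} we have used that subtracting $\ov{g_1}$ from $g_1(\rho_n)$ does not change the bracket. The case $\mathsf a=1$ of \eqref{CS1} is \eqref{covabs}.

\medskip\noindent\emph{Step 2: the equations.} We have $\Pi_hF_n-\varphi_n=\Pi_h(\ov g\,1_U)-\theta(hD)\varphi_n$. In every $L^p$ with $2\le p<\infty$, the second term tends to zero as $n\to\infty$ by \eqref{Hminus}, and the first tends to zero as $h\to0$. So Lemmas \ref{high} and \ref{pressure} imply
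\begin{equation}\label{ident}
\langle\tr E,P\rangle=\langle E:\Sigma\rangle,\qquad\Gamma\langle\mathsf a,\H\rangle+\SS(Q)\langle\mathsf a,\nabla u\rangle=0 .
\end{equation}
The strong convergence of $\SS_{\delta_n}$ also gives
\[
\langle\mathsf a,\Sigma\rangle=\A\langle\mathsf a,\nabla u\rangle-\SS(Q)^*\langle\mathsf a,\H\rangle .
\]
By the second identity in \eqref{ident}, the right side equals $\B(Q)\langle\mathsf a,\nabla u\rangle$, with $\B$ as in \eqref{defB}. Hence
\begin{equation}\label{eff}
\langle\tr E,P\rangle=\langle E:\B(Q)\nabla u\rangle .
\end{equation}

\medskip\noindent\emph{Step 3: the variance of the pressure.} Take $E=\omega\otimes\omega$ in the first identity of \eqref{ident}. Only the symmetric part of $\Sigma$ contributes, so \eqref{growth} and \eqref{CS1} give
\[
\ov{gP}-\ov g\,\ov P\le C(1+|\xi||Q|^2)\Var(g)^{1/2}\dd^{1/2}.
\]
Choose $g=T_k(P)$. Since $T_k$ is nondecreasing and $1$-Lipschitz, the left side is at least $\Var(g)$. Thus $\Var(T_k(P))$ is bounded by the right side of \eqref{var}. Letting $k\to\infty$ proves \eqref{var}.

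In particular $\ov{P^2}<\infty$ a.e. This lets us extend \eqref{CS2} to $g_1=P-g$. Indeed, apply \eqref{CS2} to $T_k(P)-g$ and let $k\to\infty$. The remainder $\langle\mathsf a,P-T_k(P)\rangle$ tends to zero in $L^1_{\rm loc}$ by Lemma \ref{pressure}.

\medskip\noindent\emph{Step 4: the sign.} Fix a constant $Q_*\in S_0$ and let $\B_*=\B(Q_*)$. Define the symmetric matrix $N(\omega)$ by
\[
N(\omega)y\cdot y'=\B_*(y\otimes\omega):(y'\otimes\omega).
\]
It is smooth and even in $\omega$, and $N\ge\nu I_3$ by \eqref{visc}. Take $e=N^{-1}\omega$ and $E=e\otimes\omega$. Then $|E|\le1/\nu$, and $\kappa:=\tr E=\omega\cdot N^{-1}\omega$ lies in $(0,1/\nu]$.

By construction $\B_*E:(y\otimes\omega)=y\cdot\omega$ for all $y$. So Plancherel's theorem gives
\[
\iint E(D)\varphi_n:\B_*\nabla(\phi u_n)=\iint\varphi_n\dv(\phi u_n).
\]
The terms with $\nabla\phi$ tend to zero by \eqref{Hminus}. Hence $\langle E:\B_*\nabla u\rangle=\Cov(g)$. Combining this with \eqref{eff} and \eqref{CS1}, we find
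\[
\Cov(g)\ge\langle\kappa,P\rangle-C|\B(Q)-\B_*|\Var(g)^{1/2}\dd^{1/2}.
\]
On the other hand, by \eqref{pos} and \eqref{CS2},
\[
\langle\kappa,P\rangle=\langle\kappa,g(\rho)\rangle+\langle\kappa,P-g(\rho)\rangle\ge-\nu^{-1}\Var(g)^{1/2}\Var(P-g)^{1/2}.
\]
The constants do not depend on $Q_*$. Outside a single null set, these inequalities hold for all $Q_*$ in a countable dense subset of $S_0$. At each remaining point we let $Q_*\to Q(t,x)$, and obtain \eqref{covsign}.
\end{proof}

\subsection{The renormalized solutions and strong convergence of density}

\begin{lemma}\label{transport}
Let $s\in\{1,\gamma\}$ and $Y=\ov{z^s}$, and let $\Psi$ be admissible and nondecreasing. Then for a.e.\ $t$,
\[
\int_U\Psi(Y(t))\,dx-\int_U\Psi(\rho_0^s)\,dx\le\int_0^t\!\!\int_U\big(\Psi(Y)-sY\Psi'(Y)\big)\dv u,
\]
with equality if $s=1$.
\end{lemma}

\begin{proof}
Put $g_k(z)=T_k(z^s)$, $Y_k=\ov{g_k}$ and $c_k=zg_k'-g_k$. By \eqref{limren} and Lemma \ref{DLlemma},
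\begin{equation}\label{Psik}
\Psi(Y_k)_t+\nabla\cdot(\Psi(Y_k)u)=\big(\Psi(Y_k)-\Psi'(Y_k)\,\ov{zg_k'}\big)\dv u-\Psi'(Y_k)\Cov(c_k).
\end{equation}
Since $0\le zg_k'\le sg_k$, the coefficient of $\dv u$ is bounded uniformly in $k$. It converges a.e.\ to $\Psi(Y)-sY\Psi'(Y)$.

The $c_k$ are uniformly Lipschitz functions of $z^s$, and $c_k=(s-1)z^s$ for $z^s\le k$. By \eqref{var}, at a.e.\ point $c_k\to(s-1)z^s$ in $L^2$ of the Young measure. If $s=1$, then \eqref{covabs} gives $\Cov(c_k)\to0$ a.e. If $s=\gamma$, then \eqref{covsign} with $g=c_k/(\gamma-1)$ gives $\liminf_k\Cov(c_k)\ge0$ a.e. Moreover, $|z-z'|^\gamma\le|z^\gamma-z'^\gamma|$, so in both cases $\Var(c_k)\le C(1+\Var(P))$. Hence
\begin{equation}\label{dom}
|\Cov(c_k)|\le C(1+|Q|^2)(1+\dd).
\end{equation}

The right side of \eqref{dom} need not be integrable, so we cut off large values of $Q$. Let $0\le\vartheta\in C_c^\infty(S_0)$ equal $1$ near the origin, and put $\vartheta_R=\vartheta(Q/R)$. This function is bounded, with $\partial_t\vartheta_R\in L^1$ and $\nabla\vartheta_R\in L^2$. By approximation we may therefore test \eqref{Psik} with $\phi(t)\vartheta_R$, where $0\le\phi\in C_c^1[0,T)$. For fixed $R$, \eqref{dom} allows us to let $k\to\infty$, by dominated convergence if $s=1$ and by Fatou's lemma if $s=\gamma$. We obtain
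\begin{multline*}
-\iint\phi'\vartheta_R\Psi(Y)-\phi(0)\int_U\vartheta_R(0)\Psi(\rho_0^s)\,dx\\
\le\iint\phi\,\Psi(Y)(\partial_t+u\cdot\nabla)\vartheta_R+\iint\phi\,\vartheta_R\big(\Psi(Y)-sY\Psi'(Y)\big)\dv u,
\end{multline*}
with equality if $s=1$. By \eqref{Qeq}, $\|(\partial_t+u\cdot\nabla)\vartheta_R\|_{L^1(U_T)}\le C/R$. Letting $R\to\infty$ completes the proof.
\end{proof}

\begin{proposition}\label{strong}
We have $\rho_n\to\rho$ strongly in $L^1(U_T)$.
\end{proposition}

\begin{proof}
Let $\hat\rho=\ov P^{1/\gamma}$, so that $\hat\rho\ge\rho$. We first show that
\begin{equation}\label{L2defect}
\hat\rho-\rho\in L^2(U_T).
\end{equation}
This plays the role of Feireisl's bound on the oscillation defect measure \cite{F01}. Let $O$ be the mean of $|P-\ov P|$ with respect to the Young measure. Since $|z-\hat\rho|^\gamma\le|z^\gamma-\ov P|$, Jensen's inequality gives $\hat\rho-\rho\le O^{1/\gamma}$. Moreover $O\le2\ov P\in L^\infty L^1$, and $O\le C(1+|\xi||Q|^2)\dd^{1/2}$ by \eqref{var}.

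If $\xi=0$, then $O\in L^2(U_T)$ and \eqref{L2defect} follows. If $\xi\ne0$, then $O\in L^1L^2$, because $Q\in L^4L^\infty$. The inequality
\[
\int_UO^{3/2}dx\le\|O\|_{L^1}^{1/2}\|O\|_{L^2}
\]
then gives $O\in L^{3/2}(U_T)$. This implies \eqref{L2defect}, since $2/\gamma\le3/2$.

Now apply Lemma \ref{transport} with $s=\gamma$ and $\Psi(y)=T_k((y+h)^{1/\gamma})$, and let $h\to0$. Apply it also with $s=1$ and $\Psi=T_k$, and subtract. Writing $\Lambda_k(z)=T_k(z)-zT_k'(z)$, we get for a.e.\ $t$
\[
\int_U\big(T_k(\hat\rho)-T_k(\rho)\big)(t)\,dx\le\int_0^t\!\!\int_U\big(\Lambda_k(\hat\rho)-\Lambda_k(\rho)\big)\dv u\le C\iint_{\{\hat\rho\ge k\}}(\hat\rho-\rho)|\dv u| .
\]
Here we used that the $\Lambda_k$ are uniformly Lipschitz and vanish on $[0,k]$. By \eqref{L2defect}, the right side tends to zero as $k\to\infty$. Hence $\hat\rho=\rho$ a.e. Since $z^\gamma$ is strictly convex, the Young measure is a Dirac mass a.e., and the proposition follows.
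\end{proof}

\subsection{The limit passage}

\begin{proof}[Proof of Theorem \ref{main}]
By Proposition \ref{strong} and Lemma \ref{pressure}, $P_n\to\rho^\gamma$ in $L^1_{\rm loc}(U_T)$. Also $T_k(\rho_n)u_n\rightharpoonup T_k(\rho)u$, and
\[
\|(\rho_n-T_k(\rho_n))u_n\|_{L^1(U_T)}\le Ck^{(1-\gamma)/2}.
\]
Hence $\rho_nu_n\rightharpoonup\rho u$. By lower semicontinuity, $\rho|u|^2\in L^\infty L^1$. In view of \eqref{unif}, we can pass to the limit in \eqref{A1} and \eqref{renorm}. This gives \eqref{mass} and its renormalized form.

Let $\zeta\in C_c^\infty(U_T)$. The sequence $\zeta\rho_nu_n$ is bounded in $L^2H^{-\alpha}$ with $\alpha<1$, and its time derivative is bounded in $L^1H^{-3}$. By \cite{Si} it converges strongly in $L^2H^{-1}$. Therefore $\iint\zeta\rho_nu_{n,i}u_{n,j}$ converges to the duality pairing of $\zeta\rho u_i$ with $u_j$. This pairing equals $\iint\zeta\rho u_iu_j$. Indeed, the two agree when $u_j$ is replaced by a bounded truncation, and the truncation can be removed because $\rho|u|^2\in L^1$.

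Furthermore $\Sigma_n\rightharpoonup\A\nabla u+\sigma$ and $f_n\rightharpoonup-\H:\nabla Q$ in the sense of distributions. By \eqref{structure} we obtain \eqref{mom}. The initial term is preserved, since $P_n$ and $\rho_n|u_n|^2$ are bounded in $L^\infty L^1$. The integrated energy inequality follows from \eqref{Aenergy} by lower semicontinuity. Thus $(\rho,u,Q)$ is a solution in the sense of Definition \ref{def}.

Finally, let $\gamma>3/2$. To pass to the limit in the differential form of \eqref{Aenergy}, it suffices to show that $\E_n\to\E$ in the sense of distributions on $(0,T)$. The free energy converges in $L^1(U_T)$. The momenta $\rho_nu_n$ are bounded in $L^\infty L^{2\gamma/(\gamma+1)}$, and $L^{2\gamma/(\gamma+1)}(U)$ is now compactly embedded in $H^{-1}(U)$. So they converge in $L^2H^{-1}(U)$, and the kinetic energies converge.

It remains to show that the pressure does not concentrate on $\partial U$. Let $d\in C^\infty(\ov U)$ be positive in $U$ and equal to the distance to $\partial U$ near the boundary. We test \eqref{A2} with $\phi(t)T_h(d)\nabla d$, where $0\le\phi\in C_c^\infty(0,T)$ and $h$ is small. This field is $O(h)$ and vanishes on $\partial U$, and its gradient is $\phi\,T_1'(d/h)\nabla d\otimes\nabla d+O(h)$. The main part of the convective term is nonnegative. Hence, by \eqref{unif},
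\[
\iint_{\{d<h\}}\phi P_n\le Ch+C\iint_{\{d<3h\}}|\Sigma_n|\le Ch^{3/10}
\]
uniformly in $n$. So the internal energies converge as well, and the proof is complete.
\end{proof}

\end{document}
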